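\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\title{Conjugator Length Functions of Finitely Generated Metabelian Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{ques}[theorem]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\D}{\mathbb D}
\newcommand{\cU}{\mathcal U}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\CL}{CL}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Ass}{Ass}

\begin{document}

\begin{abstract}
We show that the conjugator length function of a finitely generated metabelian group is at most $2^{n^2}$, up to equivalence, and we construct a finitely presented metabelian group which attains this bound. We also compute the conjugator length function of every group $\Z^d\rtimes\Z$.
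\end{abstract}

\maketitle

\section{Introduction}

A group is \emph{metabelian} if it is an extension of one abelian group by another. We study how long a conjugating element in such a group may have to be. For a finitely generated group $G$ with word length $|\cdot|$, the \emph{conjugator length function} is
\[\CL_G(n)=\max_{g\sim g',\ |g|+|g'|\leqslant n}\ \min\{|h| \mid hgh^{-1}=g'\},\]
where $\sim$ denotes conjugacy. It is to the conjugacy problem what the Dehn function is to the word problem; see the survey \cite{BRS}. We write $f\preccurlyeq g$ if $f(n)\leqslant Cg(Cn)+Cn+C$ for some $C$, and $f\approx g$ if also $g\preccurlyeq f$. The class of $\CL_G$ does not depend on the generating set. The functions $2^n$, $n^n$ and $2^{n^2}$ are pairwise inequivalent.

Here is what is known for particular metabelian groups.
\begin{enumerate}[(1)]
\item The groups $BS(1,m)$, $m\geqslant2$, have linear conjugator length \cite{Sale1}.
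\item For free metabelian groups it is at most cubic \cite{Sale2}.
\item Every integer power $n^d$, $d\geqslant 2$, occurs for a $2$-step nilpotent group \cite{BR1}, and for a model filiform group $\Z^d\rtimes\Z$ \cite{BR2}. Nilpotent groups are studied further in \cite{DV}.
\item For certain products $\Z^d\rtimes\Z^k$ with diagonalizable action, Sale proved an exponential upper bound, and a linear one when $k=1$ \cite{Sale1}.
\end{enumerate}

Bridson, Riley and Sale pose the following problem.

\begin{ques}[{\cite[Open problem 4.12]{BRS}}]\label{question}
What are the possible conjugator length functions of finitely generated, or finitely presented, metabelian groups? Of polycyclic groups? Of the groups $\Z^d\rtimes\Z$?
\end{ques}

Noskov \cite{Noskov} solved the conjugacy problem in finitely generated metabelian groups, so each has a recursive bound. Recently Miasnikov and Ushakov \cite{MU} gave a quantum polynomial-time algorithm when the number of generators is fixed. Polynomial estimates on bit size point to bounds of the shape $2^{n^C}$, with $C$ depending on the group. In the other direction, we know of no earlier metabelian example which is worse than exponential. In derived length three the conjugacy problem can be undecidable \cite{Kh}.

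Our main theorem determines the largest function that occurs, in both the finitely generated and the finitely presented case.

\begin{theorem}\label{main}
\begin{enumerate}[(1)]
\item Every finitely generated metabelian group $G$ satisfies $\CL_G(n)\preccurlyeq 2^{n^2}$.
\item There is a finitely presented metabelian group $G$ with $\CL_G(n)\approx 2^{n^2}$.
\end{enumerate}
\end{theorem}

The proof gives a bound $2^{Cn\eta(n)}$, where $\eta(n)\leqslant Cn$ measures the heights of certain algebraic points. This finer bound has the following consequences.

\begin{theorem}\label{others}
If $G$ is a finitely generated metabelian group and $G'\otimes\Q$ is finite-dimensional, then $\CL_G(n)\preccurlyeq 2^n$. Both $2^n$ and $n^n$ are conjugator length functions of finitely generated metabelian groups.
\end{theorem}

Our starting point is the method of Wang \cite{Wang} for Dehn functions: turn the question about $G$ into a membership problem in a free module over a Laurent polynomial ring, and bound the total size of the coefficients produced by division. Wang's Gr\"obner basis division loses a factor $C^{D^{2k}}$ on an input of degree $D$ in $k$ variables. For us $D$ can be as large as $2^{n^2}$, and the submodule varies with the elements being conjugated. So we prove a division theorem with polynomial loss which is uniform in the submodule (Theorem~\ref{division} and Lemma~\ref{divq}). In one variable, polynomial bounds for a fixed submodule go back to Davis and Olshanskii \cite{DO}. The other ingredient is a sharp estimate for the orbit problem in a module, to which Noskov reduced conjugacy.

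A separate, elementary argument answers the last part of Question~\ref{question} completely.

\begin{theorem}\label{cyclic}
Let $G=\Z^d\rtimes_\varphi\Z$. Let $c$ be the largest size of a Jordan block of $\varphi$ whose eigenvalue is a root of unity, with $c=1$ if there is none. Let $\Theta(n)$ be the maximum of $|\lambda^j-1|^{-1}$ over $1\leqslant j\leqslant n$ and over the eigenvalues $\lambda$ of modulus one that are not roots of unity, with $\Theta=0$ if there is none. Then
\[\CL_G(n)\approx n^c+n\,\Theta(n).\]
\end{theorem}

\emph{The structure of this paper.} Section~\ref{prelim} fixes notation and states the results we quote. Section~\ref{sdiv} proves the division theorem. Section~\ref{smod} studies the modules $M/(q-1)M$ uniformly in $q$. Theorem~\ref{main}(1) is proved in Section~\ref{smain}, and Theorem~\ref{cyclic} in Section~\ref{scyc}. Section~\ref{sex} contains the examples, and the proofs of Theorems~\ref{main}(2) and~\ref{others}.

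\section{Preliminaries}\label{prelim}

\subsection{Notation}

Let $T$ be free abelian on $t_1,\dots,t_k$, and let $R=\Z T$. Modules are finitely generated $R$-modules unless we say otherwise. The monomial $t^a$, $a\in\Z^k$, has degree $|a|=\sum|a_i|$. For an element, vector or matrix $f$ over $R$, let $\deg f$ be the largest degree of a monomial in $f$, let $|f|_1$ be the sum of the absolute values of the coefficients, and put
\[\|f\|=2+\deg f+|f|_1.\]
The \emph{format} of a matrix is the maximum of its two dimensions and its degree. If $M=R^l/\im F$ and $x\in M$, then $\|x\|$ is the least norm of a representative. Homomorphisms increase this norm by at most a constant factor, so the choice of presentation does not matter. The letter $C$ denotes constants which depend only on the fixed data and may change from line to line. Always $n\geqslant2$.

We put $M_\C=M\otimes\C$. Its \emph{associated varieties} are the zero sets in $(\C^\times)^k$ of its associated primes. The maximal ideal of a point $\alpha$ is $\fm_\alpha\subset\C T$, and $\mathcal O_\alpha$ is the ring of holomorphic germs at $\alpha$. We use the standard facts that $\mathcal O_\alpha$ is flat over $R$, and that radical ideals of $\Q T$ or $\C T$ stay radical in $\mathcal O_\alpha$.

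\subsection{Effective Commutative Algebra}

\begin{theorem}[Aschenbrenner {\cite[Theorems A and B]{Asch}}]\label{asch}
Let $F$ be a matrix over $R$ with $\deg F\leqslant D$ and $\log\|F\|\leqslant h$, where $D,h\geqslant2$. The following hold with $C$ depending only on $k$ and the dimensions of $F$.
\begin{enumerate}[(a)]
\item $\ker F$ is generated by at most $D^C$ vectors $x$ with $\deg x\leqslant D^C$ and $\log\|x\|\leqslant D^Ch$.
\item If $y\in\im F$, $\deg y\leqslant D$ and $\log\|y\|\leqslant h$, then $y=Fx$ with $\deg x,\ \log\|x\|\leqslant(Dh)^C$.
\end{enumerate}
\end{theorem}

The degree bounds are proved in \cite{Asch} for linear systems over polynomial rings over $\Z$, and $R$ is a fixed quotient of such a ring. The other bounds then follow by linear algebra over $\Z$. In particular, if $F$ has bounded format, then $\ker F=\im\sigma$ for a matrix $\sigma$ of bounded format with $\|\sigma\|\leqslant\|F\|^C$. We call $\sigma$ a \emph{syzygy matrix} of $F$.

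\begin{theorem}[van den Dries--Schmidt {\cite[\S2]{DS}}]\label{primary}
Let $\F$ be a field and let $N$ be an $\F T$-module presented by a matrix of format at most $D$. Then $N$ embeds in a direct sum of at most $c$ finitely generated modules $N_i$, where $N_i$ is $P_i$-coprimary, $P_i^cN_i=0$, and $P_i$ is generated in degree at most $c$. Here $c$ depends only on $k$ and $D$.
\end{theorem}

The reference bounds primary decompositions of ideals; apply it to the ring $\F T\oplus N$ with $N^2=0$.

\begin{theorem}[Eisenbud--Hochster \cite{EH}]\label{eh}
If $N$ is a finitely generated $P$-coprimary $\C T$-module and $P^cN=0$, then $\bigcap_\alpha\fm_\alpha^cN=0$.
\end{theorem}

\subsection{Heights}

Height means absolute logarithmic Weil height, and the height of a point is the largest height of a coordinate. The arithmetic B\'ezout inequality \cite[\S2]{KPS}, combined with Zhang's bound for the essential minimum \cite[Theorem 5.2]{Zhang}, gives the following.

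\begin{theorem}\label{bezout}
Fix a subvariety $V\subset(\C^\times)^k$ defined over $\Q$. Let $f_1,\dots,f_s\in R$ satisfy $\deg f_i\leqslant D$ and $\log\|f_i\|\leqslant h$, where $D\geqslant1$, and let $\rho=\min(s,k)$. The irreducible components of $V\cap\{f_1=\dots=f_s=0\}$ have total degree at most $CD^\rho$. In each of them, the algebraic points of height at most $CD^{\rho-1}(D+h)$ are Zariski dense.
\end{theorem}

\begin{theorem}[Masser \cite{Masser}]\label{masser}
Suppose that nonzero numbers $\beta_0,\dots,\beta_k$ have height at most $D$ and generate a number field of degree at most $D$, where $D\geqslant 2$. Then their lattice of multiplicative relations is generated by vectors with entries of size at most $D^{C}$, where $C$ depends only on $k$.
\end{theorem}

\section{Division in a Submodule of a Free Module}\label{sdiv}

In this section $C$ depends only on $k$ and the format of the matrix $F$. We divide holomorphically near the unit torus, and then round to integers. The first two lemmas follow the pattern of the Ehrenpreis--Malgrange division theorem, as presented in \cite[\S7.6]{Hor}. We give proofs because we need polynomial dependence on the radius and on the coefficients.

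\subsection{Division on a Polydisc}

Let $\D(\theta,K)$ be the open polydisc with centre $\theta$ and radius $1/K$. Write $z=(z',z_k)$, and assume that $K\geqslant2$ and $|\theta_i|\leqslant K$. Let $\Phi$ be a polynomial of bounded degree with coefficients at most $K^C$, whose leading coefficient in $z_k$ is a nonzero integer. Then there are a disc $D$ about $\theta_k$, of radius between $1/(4K)$ and $1/(2K)$, and a polydisc $\D'=\D(\theta',K^C)$ such that
\begin{equation}\label{sep}
|\Phi|\geqslant K^{-C}\quad\text{on }\D'\times\partial D.
\end{equation}
Indeed, by the pigeonhole principle we can keep $\partial D$ at distance $1/(CK)$ from the roots of $\Phi(\theta',\cdot)$, and the derivatives of $\Phi$ are at most $K^C$ near $\theta$.

\begin{lemma}\label{local}
Let $F$ be a matrix over $\Z[z_1,\dots,z_k]$, and let $K\geqslant\|F\|$ and $|\theta_i|\leqslant K$. Suppose that $u_0$ is holomorphic on $\D(\theta,K)$ and $v=Fu_0$ is bounded by $1$. Then $v=Fu$ on $\D(\theta,K^C)$, with $u$ holomorphic and bounded by $K^C$.
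\end{lemma}

\begin{proof}
We use induction on $k$, and assume $F\neq0$. Since the system has a solution, it is equivalent to the subsystem given by a maximal independent set of rows. Multiply this by the adjugate of a nonsingular square block. After renaming $v$, now bounded by $K^C$, the system becomes
\[\Delta u'+F_1u''=v,\qquad u=(u',u''),\]
where $\Delta$ is a nonzero polynomial. If $\Delta$ is constant, as it is when $k=0$, take $u=(v/\Delta,0)$.

Otherwise, after a bounded unimodular change of variables, the leading coefficient of $\Delta$ in $z_k$ is an integer. These steps only replace $K$ by $K^C$. Choose $\D'$ and $D$ as in \eqref{sep} for $\Delta$. Every $g$ holomorphic near $\D'\times\overline D$ can be written as $g=\Delta a+b$ on $\D'\times D$, where
\[a=\frac1{2\pi i}\int_{\partial D}\frac{g(z',\zeta)\,d\zeta}{\Delta(z',\zeta)(\zeta-z_k)},\qquad
b=\frac1{2\pi i}\int_{\partial D}\frac{g(z',\zeta)}{\Delta(z',\zeta)}\,\frac{\Delta(z',\zeta)-\Delta(z)}{\zeta-z_k}\,d\zeta.\]
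Here $b$ is a polynomial in $z_k$ of bounded degree. In this way write $v=\Delta a+b$ and $u_0''=\Delta a''+b''$. The coefficients of $b$ are bounded by $K^C$, and so is $a$ when $z_k$ lies in the concentric disc of half the radius. With $g=u_0'+F_1a''-a$ we have
\[\Delta g+F_1b''=b.\]

Factor $\Delta=\Delta^-\Delta^+$ as a polynomial in $z_k$, where $\Delta^-$ is monic and carries the roots in $D$. Both factors have holomorphic coefficients on $\D'$. These are bounded by $K^C$, because the roots of $\Delta$ are. Since $|\Delta^-|\leqslant1$ on $\D'\times\overline D$, the minimum principle gives $|\Delta^+|\geqslant K^{-C}$ there.

The function $\Delta^+g=(b-F_1b'')/\Delta^-$ is rational in $z_k$ and has no pole in $D$, so it is a polynomial in $z_k$. Hence
\[\Delta p'+F_1p''=\Delta^+b\]
has a solution which is polynomial of bounded degree in $z_k$, namely $\Delta^+(g,b'')$. Comparing coefficients of powers of $z_k$ turns this into a solvable system on $\D'$. Its matrix is over $\Z[z']$, has bounded format, and has norm at most $K^C$. By induction there is a solution $p$ bounded by $K^C$ on a smaller polydisc. Take $u=(a,0)+p/\Delta^+$.
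\end{proof}

\subsection{Division near the Unit Torus}

Let $\mathbb S=\{z\mid |z_1|=\dots=|z_k|=1\}$. For $\theta\in\mathbb S$ and $0\leqslant j\leqslant k$, put
\[\cU_j(\theta,K)=\bigl\{z\ \bigm|\ ||z_i|-1|<1/K\text{ for }i\leqslant j,\quad |z_i-\theta_i|<1/K\text{ for }i>j\bigr\}.\]
Thus $\cU_0(\theta,K)=\D(\theta,K)$, while $\cU(K):=\cU_k(\theta,K)$ is a neighbourhood of $\mathbb S$. On $\cU(K)$ a monomial of degree at most $K$ has modulus between $1/4$ and $4$.

For holomorphic vectors, $f\equiv g\pmod F$ means that every germ of $f-g$ is in the image of $F$. The sets $\cU_j$ are Stein, so on them this means that $f-g=Fu$ for a holomorphic $u$, by Cartan's Theorem B.

\begin{lemma}\label{glue}
Let $F$ be a matrix over $R$, let $K\geqslant\|F\|$, and let $f$ be holomorphic on $\cU_j(\theta,K)$.
\begin{enumerate}
\item[$(a_j)$] If $f\equiv0\pmod F$ and $|f|\leqslant1$, then $f=Fu$ on $\cU_j(\theta,K^C)$ with $|u|\leqslant K^C$.
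\item[$(b_j)$] Suppose that, for each $\xi\in\mathbb S$ with $\xi_i=\theta_i$ for $i>j$, the vector $f$ is congruent modulo $F$ on $\D(\xi,K)$ to one bounded by $1$. Then $f$ is congruent on $\cU_j(\theta,K^C)$ to a vector bounded by $K^C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement $(b_0)$ is trivial, and $(a_0)$ is Lemma~\ref{local} after multiplication by a monomial.

Next, $(b_j)$ for all matrices implies $(a_j)$. Indeed, write $f=Fu_0$ and let $\sigma$ be a syzygy matrix of $F$. By flatness, the bounded local solutions given by $(a_0)$ are congruent to $u_0$ modulo $\sigma$. Apply $(b_j)$ to $\sigma$ and $u_0$.

It remains to deduce $(b_{j+1})$ from $(a_j)$ and $(b_j)$. For $|\omega|=1$, let $\theta^\omega$ be $\theta$ with coordinate $j+1$ replaced by $\omega$. By $(b_j)$ there are $K_1=K^C$ and vectors $g_\omega\equiv f$ on $\cU_j(\theta^\omega,K_1)$, bounded by $K_1$. By $(a_j)$ there is $K_2=K^C\geqslant2K_1$ such that, whenever $|\omega-\omega'|\leqslant1/(2K_1)$, we have $g_\omega-g_{\omega'}=Fh$ on $\cU_j(\theta^\omega,K_2)$ with $|h|\leqslant K_2$.

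Let $L=\lceil100K_2\rceil$ and $\omega_\nu=e^{2\pi i\nu/L}$ for $\nu\in\Z/L$, and write $g_{\omega_\nu}-g_{\omega_{\nu-1}}=Fh_\nu$ in this way. Let $\gamma_\nu$ be the outward radial segment of length $1/K_2$ with midpoint $\omega_\nu$. Put
\[H(z)=\sum_\nu\frac1{2\pi i}\int_{\gamma_\nu}\frac{h_\nu(z_1,\dots,z_j,\zeta,z_{j+2},\dots,z_k)}{\zeta-z_{j+1}}\,d\zeta.\]
On $\cU_{j+1}(\theta,4K_2)$ define $g=g_{\omega_\nu}-FH$ when $z_{j+1}$ lies between $\gamma_\nu$ and $\gamma_{\nu+1}$. The function $H$ continues analytically across $\gamma_\nu$ from either side, with jump $h_\nu$. So the jumps of $g$ cancel, $g$ is holomorphic, and $g\equiv f$.

To bound the $\nu$th integral, move $\gamma_\nu$ to the semicircle with the same endpoints on the side away from $z_{j+1}$. This semicircle is at distance at least $1/(4K_2)$ from $z_{j+1}$. Hence $|H|\leqslant CLK_2$, and $|g|\leqslant K^C$.
\end{proof}

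\subsection{Division over the Integers}

\begin{lemma}\label{round}
Let $f\in R^l$, and let $K$ be at least $\|F\|$, $\deg f$ and $\log\|f\|$. Suppose that on each $\D(\theta,K)$, $\theta\in\mathbb S$, the vector $f$ is congruent modulo $F$ to a holomorphic vector bounded by $K$. Then the class of $f$ in $R^l/\im F$ has norm at most $K^C$.
\end{lemma}

\begin{proof}
By Lemma~\ref{glue}$(b_k)$ and then $(a_k)$, there is $K_1=K^C$ such that $f=g+Fu$ on $\cU(K_1)$, with $|g|\leqslant K_1$ and $|u|\leqslant2^{K_1}$. By Cauchy's estimate, the Laurent coefficients satisfy
\[|g_a|\leqslant K_12^{-|a|/K_1},\qquad|u_a|\leqslant2^{K_1-|a|/K_1}.\]
We may replace all coefficients by their real parts. Let $\tilde u$ be obtained by rounding each coefficient of $u$ to a nearest integer. Then $\deg\tilde u\leqslant CK_1^2$. Each coefficient of $u-\tilde u$ is at most $\min(1/2,|u_a|)$ in size, so $|u-\tilde u|_1\leqslant K^C$. Therefore the integral vector $f-F\tilde u=g+F(u-\tilde u)$ has norm at most $K^C$.
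\end{proof}

\begin{theorem}[Division]\label{division}
Let $F$ be a matrix over $R$ and let $y\in\im F$. Then $y=Fx$ for a vector $x$ over $R$ with $\|x\|\leqslant(\|F\|\,\|y\|)^C$, where $C$ depends only on $k$ and the format of $F$.
\end{theorem}

\begin{proof}
Let $K=\|F\|\,\|y\|$. Theorem~\ref{asch} gives a solution $x_0$ with $\deg x_0,\ \log\|x_0\|\leqslant K^C$. Since $|y|\leqslant4K$ on $\cU(K)$, Lemma~\ref{glue}$(a_0)$ gives a holomorphic solution bounded by $K^C$ on each $\D(\theta,K^C)$. It is congruent to $x_0$ modulo a syzygy matrix $\sigma$. Apply Lemma~\ref{round} to $\sigma$ and $x_0$.
\end{proof}

\begin{corollary}\label{preimage}
Let $\phi:M'\to M$ be a fixed homomorphism of modules. Every $y\in\phi(M')$ has a preimage $x$ with $\|x\|\leqslant\|y\|^C$, where $C$ depends on $\phi$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{division} to a matrix of $\phi$ placed next to a presentation matrix of $M$.
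\end{proof}

\section{The Modules $M/(q-1)M$}\label{smod}

Fix a module $M$. For $q\in T$ with $\deg q\leqslant n$ we study $M_q:=M/(q-1)M$. Constants may depend on $M$, but not on $q$ or $n$.

\subsection{A Reduction Lemma}

Call a module \emph{small} if it is presented by a matrix of format at most $C$ and norm at most $n^C$. A fixed module is small.

The elements of $T$ that act unipotently on $M$ form a subgroup. Let $s_1,s_2,\dots$ be a basis of it, with $(s_i-1)^cM=0$. Then $q=\prod s_i^{a_i}$ acts on $M$ as
\begin{equation}\label{flat}
q^\flat=\prod_i\sum_{j<c}\binom{a_i}{j}(s_i-1)^j,\qquad\deg q^\flat\leqslant C,\quad\|q^\flat\|\leqslant n^C.
\end{equation}
So $M_q$ is small when $q$ acts unipotently. The next lemma reduces our estimates to this case and to the case of a domain. Recall that the normalization of $R/P$, for a prime $P$, is a finitely generated $R$-module.

\begin{lemma}\label{reduce}
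Consider a property of pairs $(M,X)$, with $M$ a module and $X\subset T$, which passes to subsets and finite unions of the sets $X$. Suppose the following.
\begin{enumerate}[(1)]
\item It holds if every $q\in X$ acts unipotently on $M$.
\item For each prime $P$ and $X=T\setminus(1+P)$, it holds for $R/P$ or for the normalization of $R/P$.
\item If $q-1$ is injective on $M$ for all $q\in X$, it passes from $M$ to any submodule $M'$.
\item If $q-1$ is injective on $M/M'$ for all $q\in X$, it passes from $M'$ and $M/M'$ to $M$.
\end{enumerate}
Then it holds for $(M,T)$, for every $M$.
\end{lemma}

\begin{proof}
Partition $T$ into finitely many sets $X$ according to which associated primes of $M$ contain $q-1$. For $q\in X$, let $M_0$ be the submodule of elements killed by a power of $q-1$. It depends only on $X$, since it is the intersection of the primary components of $0$ whose primes do not contain $q-1$. By (1) and (4) we may replace $M$ by $M/M_0$. So assume that no associated prime contains $q-1$.

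Let $P$ be maximal in $\Ass M$, and let $M'$ be the submodule killed by $P$. It is nonzero and torsion-free over $R/P$, so it embeds in a finite direct sum of copies of $R/P$. By (2), (3) and (4), the property holds for $M'$. Multiplication by the generators of $P$ embeds $M/M'$ in a power of $M$, so $\Ass(M/M')\subset\Ass M$. Noetherian induction and (4) finish the proof.
\end{proof}

\begin{lemma}\label{filter}
There is a finite list of normalizations $B$ of rings $R/P$ such that each $M_q$ has a filtration of length at most $C$ in which every factor embeds either in a small module, or in $B/(q-1)B$ for some $B$ in the list in which $q\neq1$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{reduce}. Conditions (1) and (2) are clear. In (3), the kernel of $M'_q\to M_q$ is isomorphic to the kernel of $q-1$ on the fixed module $M/M'$. In (4), the sequence $0\to M'_q\to M_q\to(M/M')_q\to0$ is exact.
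\end{proof}

\subsection{Heights and Periods}

For a module $N$, let $\eta(N)$ be the least positive integer $\eta$ such that the algebraic points of height at most $\eta$ are Zariski dense in each associated variety of $N_\C$.

\begin{lemma}\label{height}
If $N$ is small, then $\eta(N)\leqslant C\log n$. In general, $\eta(M_q)\leqslant Cn$.
\end{lemma}

\begin{proof}
Let $N$ be small. Taking syzygy matrices repeatedly gives the first $k$ maps $F_1,\dots,F_k$ of a free resolution, with bounded format and norm at most $n^C$. Let $W$ be an associated variety, of codimension $i$. If $i=0$, then the torsion points are dense in $W$.

Let $i>0$. By the Auslander--Buchsbaum formula, $N_\C$ has projective dimension $i$ at the generic point of $W$, so the cokernel of $F_i$ is not free there. It is free at every point of codimension less than $i$. Hence $W$ is a component of the locus where $F_i$ drops rank. Apply Theorem~\ref{bezout} to the minors of $F_i$.

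Now consider $B/(q-1)B$ as in Lemma~\ref{filter}, and let $V$ be the complex zero set of $P$. Since $B_\C$ is normal and finite over $(R/P)_\C$, the associated varieties have codimension one in $V$. So they are components of $V\cap\{q=1\}$, and Theorem~\ref{bezout} with $s=1$ gives the bound $Cn$. Finally, an associated variety of $(M_q)_\C$ is an associated variety of one of the factors in Lemma~\ref{filter}.
\end{proof}

Say that a positive integer $e$ \emph{controls} $N$ if $e$ kills the $\Z$-torsion of $N$, and $s^ey=y$ whenever $y\in N$ has a finite orbit under $s\in T$. This passes to submodules of $N$, to direct sums, and to multiples of $e$.

\begin{lemma}\label{period}
$M_q$ is controlled by an integer $e\leqslant2^{Cn}$.
\end{lemma}

\begin{proof}
We begin with two observations.

(A) \emph{If $e'$ controls $N'$ and $e''$ controls $N/N'$, then $e'^2e''$ controls $N$.} The claim about torsion is clear. Let $y$ have a finite $s$-orbit, and put $v=s^{e'e''}$. Then $y'=(v-1)y$ lies in $N'$ and has a finite $s$-orbit, so $v$ fixes it. Thus $v^jy=y+jy'$. It follows that $y'$ is $\Z$-torsion, and so $v^{e'}y=y$.

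(B) \emph{Let $N$ be $P$-coprimary with $P^vN=0$, and let $\mu_P$ be the number of roots of unity in the residue field of $P$. Then $N$ is controlled by $\mu_P$ if this field has characteristic $0$, and by $\mu_Pp^v$ if it has characteristic $p$.} If a nonzero element has a finite $s$-orbit, then $s$ is a root of unity modulo $P$, so $s^{\mu_P}\in1+P$. In characteristic $0$ the module is $\Z$-torsion-free, and a unipotent operator fixes its periodic points. In characteristic $p$ we have $p\in P$, and the $p$th power map sends $1+P^i$ into $1+P^{i+1}$.

By (A), it suffices to treat the two kinds of modules in Lemma~\ref{filter}.

\emph{Small modules.} Let $N=R^l/\im F$. For an integer $j\geqslant 1$, Theorem~\ref{asch}(a) shows that the solutions of $jy=Fx$ are generated by boundedly many pairs $(y,x)$ of bounded degree, with bounds independent of $j$.

First take $j=\tau$, the exponent of the $\Z$-torsion of $N$. The restriction of $F$ to vectors of that bounded degree is an integer matrix of bounded size, with entries at most $n^C$. Each generator $y$ is in its rational column space, so a nonzero minor of maximal size multiplies each $y$ into $\im F$. Hence $\tau\leqslant n^C$.

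Next take $j=p$, a prime. Applying Theorem~\ref{asch}(a) once more, we see that $N[p]=\{y\in N\mid py=0\}$ has a presentation of bounded format over $\F_pT$. Apply Theorem~\ref{primary}. By B\'ezout's inequality, the algebraic closure of the prime field in the residue field of each $P_i$ has bounded degree. So by (B), $N[p]$ is controlled by some $e_p\leqslant p^C$. In the same way, $N\otimes\Q$ is controlled by a bounded integer.

The $p$-primary torsion of $N$ has a filtration of length $v_p(\tau)$ whose factors embed in $N[p]$. Applying (A) repeatedly, with the bottom factor as $N'$, shows that it is controlled by $e_p^{2v_p(\tau)}$. So the torsion submodule is controlled by an integer at most $\tau^C$, and $N$ by one at most $n^C$.

\emph{The modules $B/(q-1)B$.} By normality, this module embeds in $\bigoplus B/P^{(v_P(q-1))}$, where $P$ runs over the height one primes of $B$ containing $q-1$. We must bound the product of the numbers given by (B).

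Let $u_1,\dots,u_d\in B$ be a fixed transcendence basis over the prime field. They generate a polynomial ring $A$ over $\Z$ or $\F_p$. Let $\delta$ be the degree of the extension of fraction fields. Multiplication by $t_i^{\pm1}$ is given by fixed $\delta\times\delta$ matrices with a common denominator $g\in A$. So the norm $a$ of $g^n(q-1)$ is a nonzero element of $A$ with
\[\deg a\leqslant Cn,\qquad\text{and, in characteristic $0$,}\quad|a|_1\leqslant2^{Cn}.\]
By the Cayley--Hamilton theorem, $q-1$ divides $a$ in $B$.

By Noether normalization we can choose the $u_i$ so that $B[1/b]$ is finite over $A[1/b]$, for a positive integer $b$ which is $1$ in positive characteristic. A height one prime $P$ not containing $b$ lies over an irreducible $\pi\in A$. There are at most $\delta$ such primes over $\pi$. Each has residue degree at most $\delta$, and $v_P(q-1)\leqslant\delta v_\pi(a)$. There are two cases.
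\begin{itemize}
\item If $\pi$ is a rational prime $p$, then $\mu_P\leqslant p^\delta$. The primes over $\pi$ contribute at most $p^{Cv_p(a)}$.
\item If $\pi$ is nonconstant, the residue field of $P$ has the characteristic of $B$. It has degree at most $\delta\deg\pi$ over a purely transcendental extension of the prime field, so $\mu_P\leqslant C^{\deg\pi}$. The primes over $\pi$ contribute at most $C^{v_\pi(a)\deg\pi}$.
\end{itemize}
The product of these contributions is at most $2^{Cn}$.

There remain the finitely many height one primes $P$ containing $b$, where $B$ has characteristic $0$. For each of them $\mu_P$ is a constant, and the residue field has transcendence degree $d$ over some $\F_p$. Choose new $u_i$ whose residues are algebraically independent, and form $a$ again. Then $v_P(q-1)\leqslant v_P(a)=v_P(p)\,v_p(a)\leqslant Cn$.
\end{proof}

\subsection{Jets}

We show that elements of $(M_q)_\C$ are detected by jets of bounded order. Part (a) of the next lemma is contained in the uniform Artin--Rees theorem of \cite{DOC}.

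\begin{lemma}\label{AR}
Fix $M'\subset M$ and $j\geqslant1$. There is $j'$ such that, for all $\alpha\in(\C^\times)^k$:
\begin{enumerate}[(a)]
\item $M'_\C\cap\fm_\alpha^{j'}M_\C\subset\fm_\alpha^jM'_\C$;
\item if $q-1$ is injective on $M$, $x\in M_\C$ and $(q-1)x\in\fm_\alpha^{j'}M_\C$, then $x\in\fm_\alpha^jM_\C$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (b). If $q(\alpha)\neq1$, any $j'\geqslant j$ works. If $q=t^a$ and $q(\alpha)=1$, then in $\mathcal O_\alpha$ the element $q-1$ is a unit times
\[\ell_{a,\alpha}=\sum_ia_i\log(t_i/\alpha_i).\]
This germ makes sense for all $a\in\C^k$. Let $\Omega$ be the set of $(a,\alpha)\in\C^k\times(\C^\times)^k$ such that the form $\sum a_i\,dt_i/t_i$ is nonzero on the smooth locus of every associated variety of $M_\C$ through $\alpha$. It is constructible. It contains all the pairs we need, because $q$ is nonconstant on those varieties.

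The associated primes of $M\otimes_R\mathcal O_\alpha$ are the analytic branches at $\alpha$ of the associated varieties. So for $(a,\alpha)\in\Omega$, the germ $\ell_{a,\alpha}$ acts injectively on this module. By the Artin--Rees lemma, the implication
\[\ell_{a,\alpha}x\in\fm_\alpha^{j'}(M\otimes_R\mathcal O_\alpha)\ \Longrightarrow\ x\in\fm_\alpha^j(M\otimes_R\mathcal O_\alpha)\]
holds for some $j'\geqslant j$ depending on $(a,\alpha)$.

Let $Z_{j'}\subset\Omega$ be the set where it fails. Failure is a condition of linear algebra on jets of order $j'$, whose coefficients are regular functions of $(a,\alpha)$. So the $Z_{j'}$ are constructible. They decrease and have empty intersection. A decreasing sequence of nonempty constructible sets over $\C$ has nonempty intersection, since the Zariski closures stabilize and Baire's theorem applies. Hence some $Z_{j'}$ is empty.

The same argument, with parameter $\alpha$ alone, proves (a).
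\end{proof}

\begin{lemma}\label{jets}
There is $c$ such that, for every $q\in T$, we have $\bigcap_{\alpha\in\Sigma}\fm_\alpha^c(M_q)_\C=0$, where $\Sigma$ is the set of algebraic points of height at most $\eta(M_q)$.
\end{lemma}

\begin{proof}
We first prove the statement with the intersection taken over all complex points, using Lemma~\ref{reduce}. We omit the subscript $\C$. Theorems~\ref{primary} and~\ref{eh} give a uniform $c$ for all small modules, which proves (1).

For (2), let $B$ be the normalization, which we may assume to have characteristic $0$. Suppose it has $b$ generators as a module. Take $j'$ from Lemma~\ref{AR}(b) with $j=1$, and put $c=bj'$. Let $q-1$ vanish to order $v>0$ along a prime divisor $Z$ of $\operatorname{Spec}B$. Let $\beta$ be a general point of $Z$, with image $\alpha$. The ring $B/\fm_\alpha^{j'}B$ is a product of local rings. Applying Lemma~\ref{AR}(b) to a lift of the idempotent at $\beta$ shows that $q-1\notin\fm_\alpha^{j'}B_\beta$. Since $\fm_\beta^b\subset\fm_\alpha B_\beta$, we get $v<c$.

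Suppose now that $y\in(q-1)B+\fm_\alpha^cB$ for all $\alpha$. Then $y\in\fm_\beta^v$ for general $\beta\in Z$, so $y$ vanishes to order at least $v$ along $Z$. By normality, $y\in(q-1)B$.

For (3), suppose that $y\in M'$ and $y\in(q-1)x_\alpha+\fm_\alpha^cM'$, with $x_\alpha\in M'$, for every $\alpha$. If $c$ is large, then $y=(q-1)x$ for some $x\in M$. By Lemma~\ref{AR}(b), $x-x_\alpha\in\fm_\alpha^jM$, where $j$ can be made as large as we please by increasing $c$. So the image of $x$ in the fixed module $M/M'$ lies in $\bigcap_\alpha\fm_\alpha^j(M/M')$, which is zero for large $j$. Hence $x\in M'$.

For (4), suppose that $y\in(q-1)x_\alpha+\fm_\alpha^cM$ for every $\alpha$, with $c$ large. By the statement for $M/M'$, we may change $y$ by an element of $(q-1)M$ and assume $y\in M'$. By Lemma~\ref{AR}(b) for $M/M'$, there is $x'_\alpha\in M'$ with $x_\alpha-x'_\alpha\in\fm_\alpha^{j'}M$, where $j'\leqslant c$ is large. Then
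\[y-(q-1)x_\alpha'\in M'\cap\fm_\alpha^{j'}M\subset\fm_\alpha^jM'\]
with $j$ large. The statement for $M'$ gives $y\in(q-1)M'$.

It remains to restrict to $\Sigma$. Let $N=(M_q)_\C$. If $\bigcap_{\alpha\in\Sigma}\fm_\alpha^cN\neq0$, then this submodule contains an element $y$ whose annihilator is an associated prime $P$ of $N$. The set $Y=\{\alpha\mid y\notin\fm_\alpha^cN\}$ is constructible, lies in the variety of $P$, and misses $\Sigma$. So it is not dense in that variety, and some $g\notin P$ vanishes on $Y$. Then $g^cy\neq0$ lies in $\fm_\alpha^cN$ for every $\alpha$, a contradiction.
\end{proof}

\section{Main Theorem}\label{smain}

\subsection{Preparation}

Let $G$ be metabelian with $k$ generators, so that $\bar T=G/G'$ is a quotient of $T$. We recall the Magnus embedding \cite{Magnus}. A word traces a path in the Cayley graph of $\bar T$. It thus gives a $1$-chain $x\in(\Z\bar T)^k$ and an endpoint $r$, with boundary $\partial x=r-1$. If $\mathcal N$ is the kernel of the map from the free group onto $\bar T$, then this identifies the free group modulo $\mathcal N'$ with the group of all such pairs. The group $G$ is the quotient of this group by a submodule $S$ of $\ker\partial$. So with $M=(\Z\bar T)^k/S$, the \emph{Magnus module},
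\[G=\{(x,r)\in M\rtimes\bar T\mid\partial x=r-1\},\qquad(x,r)(x',r')=(x+rx',rr').\]

A word of length $n$ gives $\|x\|\leqslant Cn$. Conversely,
\begin{equation}\label{length}
|(x,r)|\leqslant C\|x\|^2\qquad\text{for }(x,r)\in G.
\end{equation}
Indeed, a chain of least norm representing $x$ is the sum of a path from $1$ to $r$ and some loops. Their total length is at most $\|x\|$, and they lie within distance $\|x\|$ of $1$. Join each loop to $1$ by a path traversed in both directions.

Put $\eta_M(n)=\max\{\eta(M_q)\mid\deg q\leqslant n\}$.

\begin{proposition}\label{main2}
Let $G$ be a finitely generated metabelian group with Magnus module $M$, or let $G=M\rtimes T$ for a module $M$. Then $\CL_G(n)\leqslant2^{Cn\eta_M(n)}$.
\end{proposition}

We prove this in Section~\ref{sproof}.

\begin{proof}[Proof of Theorem~\ref{main}(1)]
By Lemma~\ref{height}, $\eta_M(n)\leqslant Cn$. So $\CL_G(n)\leqslant2^{Cn^2}\preccurlyeq2^{n^2}$.
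\end{proof}

\subsection{Main Lemmas}

The element $(x,r)$ conjugates $(m,q)$ to $(m',q)$ exactly when
\begin{equation}\label{conj}
rm-m'=(q-1)x.
\end{equation}
We bound first $r$ and then $x$.

\begin{lemma}\label{orbit}
Fix $M$. Let $q\in T$ and $m,m'\in M$ satisfy $\deg q,\|m\|,\|m'\|\leqslant n$, and put $\eta=\eta(M_q)$. If $r_0m=m'$ in $M_q$ for some $r_0\in T$, then $rm=m'$ in $M_q$ for some $r\in T$ with $\deg r\leqslant2^{Cn\eta}$.
\end{lemma}

\begin{proof}
Put $N=M_q$, and let $J\subset R$ be the annihilator of the image of $m$ in $N$. We may assume $J\neq R$. Let $F$ present $M$, and apply Theorem~\ref{asch} to the matrix $(m\mid F\mid(q-1)I)$. We obtain generators of $J$, and an element $\psi\in R$ with $\psi m=m'$ in $N$, all of degree and logarithmic norm at most $n^C$. Since $\psi\equiv r_0\pmod J$, it is a unit in $R/J$.

For $(a,j)\in\Z^k\times\Z$ put $v=t^a\psi^j\in R/J$. Let $c$ and $\Sigma$ be as in Lemma~\ref{jets}.

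\emph{Step 1. The unit $v$ has finite order if and only if the following hold.}
\begin{enumerate}[(i)]
\item For each prime field $\F$, $v$ is constant on each irreducible component of the zero set of $J$ in $(\overline\F{}^\times)^k$.
\item On each component $W$ in characteristic $0$, the value of $v$ at a chosen point $\alpha_W$ is a root of unity.
\item For each $\alpha\in\Sigma$ with $m\notin\fm_\alpha^cN_\C$, we have $vm=v(\alpha)m$ in $N_\C/\fm_\alpha^cN_\C$.
\end{enumerate}

The points in (iii) are zeros of $J$, so $v(\alpha)$ is defined. Suppose that $v$ has finite order. Then (i) and (ii) are clear. On the submodule generated by $m$ in $N_\C/\fm_\alpha^cN_\C$, the operator $v/v(\alpha)$ is unipotent and of finite order, which gives (iii).

Conversely, by (i) and (ii), $v$ is a root of unity modulo each minimal prime of $R/J$. So $v^b-1$ is nilpotent for some $b\geqslant1$. By (iii) and Lemma~\ref{jets}, $(v^b-1)m=0$ in $N_\C$. Thus $v^b-1$ is both nilpotent and $\Z$-torsion in $R/J$, and the binomial formula shows that $v^b$ has finite order.

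\emph{Step 2. Each of these conditions is a system of homogeneous linear equations in $(a,j)$, with algebraic coefficients of height at most $Cn\eta$.}

In (i), consider the graph of $\psi$ over the component, and its closure in $\mathbb P^{k+1}$. This has degree at most $n^C$, by B\'ezout's inequality. The function $v$ is constant exactly when it has order zero along every prime divisor of the normalization. The orders of the coordinate functions $t_i$ and $\psi$ along such a divisor are at most the degree in absolute value. So we get integer equations with coefficients at most $n^C$.

In (ii), we choose $\alpha_W$ as follows. Take a hypersurface $H\subset\mathbb P^k$ of degree at most $n^C$ which contains the coordinate hyperplanes and the other components, but not $W$. Choose successively $\dim W$ hyperplanes whose intersection misses $\overline W\cap H$. At each step it suffices to avoid one point on each of at most $n^C$ components, so their coefficients can be integers of size at most $n^C$. These hyperplanes meet $\overline W$ in a nonempty finite set disjoint from $H$. Let $\alpha_W$ be a point of this set.

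The point $\alpha_W$ is an isolated common zero of $J$ and the linear forms. By Theorem~\ref{bezout}, it has height at most $n^C$ and at most $n^C$ Galois conjugates. Now Theorem~\ref{masser}, applied to its coordinates and $\psi(\alpha_W)$, again gives integer equations with coefficients at most $n^C$.

In (iii), substitute $t_i=\alpha_i(1+z_i)$ and work over $\Lambda=\overline\Q[z]/(z_1,\dots,z_k)^c$, an algebra of bounded dimension. The entries of $F$, $q$, $m$ and $m'$ have norm at most $Cn$, so their Taylor coefficients have height at most $Cn\eta$. Let $J_\alpha\subset\Lambda$ be the annihilator of $m$ modulo $\fm_\alpha^c$. By Cramer's rule, $J_\alpha$ is defined by linear equations of height at most $Cn\eta$. For the same reason there is $\psi_\alpha\in\Lambda$, with coefficients of height at most $Cn\eta$, such that $\psi_\alpha m=m'$ modulo $\fm_\alpha^c$.

We have $\psi_\alpha\equiv\psi\pmod{J_\alpha}$, and so $\psi_\alpha(0)\neq0$. Taking logarithms, which are finite sums in $\Lambda$, condition (iii) becomes
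\[\sum_ia_i\log(1+z_i)+j\log\frac{\psi_\alpha}{\psi_\alpha(0)}\in J_\alpha.\]
This has the required form.

\emph{Step 3.} Adjoin the Galois conjugates of all these equations. This does not change the rational solutions. The resulting subspace is defined over $\Q$, and is cut out by at most $k+1$ of the equations. Their reduced row echelon form is therefore rational, with entries of height at most $Cn\eta$. Let $E\subset\Q^{k+1}$ be the space of rational solutions.

Write $T$ additively, and let $L\leqslant T$ be the stabilizer of the image of $m$ in $N$. By Step 1,
\[r_0+\Q L=\{a\in\Q^k\mid(a,-1)\in E\}.\]
So this affine space contains a point $r_1$ of size at most $2^{Cn\eta}$, and $\Q L$ has a basis of integer vectors $s_i$ of size at most $2^{Cn\eta}$. The orbit of $m$ under each $s_i$ is finite. By Lemma~\ref{period}, $es_i\in L$ for some $e\leqslant2^{Cn}$. Subtracting an integer combination of the $es_i$ from $r_0$ brings it within $\sum_i|es_i|$ of $r_1$.
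\end{proof}

To bound $x$ we need to extend functions from a variety to its neighbourhood.

\begin{lemma}\label{extend}
Fix a prime $P\subset R$ with $P\cap\Z=0$, and let $V\subset(\C^\times)^k$ be its zero set. There is $\Delta\in R\setminus P$ with the following property. If $\theta\in\mathbb S$, $K\geqslant2$, and $f\in\C T$ satisfies $|f|\leqslant1$ on $V\cap\D(\theta,K)$, then $\Delta f$ is congruent modulo $P$ on $\D(\theta,K^C)$ to a holomorphic function bounded by $C$.
\end{lemma}

\begin{proof}
We may assume that $d=\dim V<k$. Let $\overline V$ be the closure of $V$ in $\C^k$. Choose rational linear coordinates $(z',z_{d+1},\dots,z_k)$ such that $z':\overline V\to\C^d$ is finite and $z_{d+1}$ generates the fraction field of $R/P$ over $\Q(z')$. Let $\Phi_i(z',z_i)$ be the monic minimal polynomial of $z_i$, and put $\Phi=\Phi_{d+1}$. Let $\Delta\in R$ be a nonzero integer multiple of $\partial\Phi/\partial z_{d+1}$.

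By \eqref{sep} there is a polydisc $Y=\D'\times D_{d+1}\times\dots\times D_k$, with $\D(\theta,K^C)\subset Y\subset\D(\theta,K)$, such that $\Phi_i$ has no zero on $\D'\times\partial D_i$. So $V\cap Y$ is open and closed in the part of $\overline V$ over $\D'$. Off the discriminant of $\Phi$ it is a covering of $\D'$, and $z_{d+1}$ separates the points of each fibre. There define
\[g(z)=\sum_{\xi\in V\cap Y,\ \xi'=z'}f(\xi)\,\frac{\Phi(z',z_{d+1})}{z_{d+1}-\xi_{d+1}}.\]
Each term is a polynomial in $z_{d+1}$ with bounded coefficients. So $g$ is holomorphic and bounded by $C$, and it extends to $Y$ by Riemann's theorem. It equals $f\,\partial\Phi/\partial z_{d+1}$ on a dense subset of $V\cap Y$, hence on all of it. Since $P$ stays radical in each $\mathcal O_\alpha$, the two functions are congruent modulo $P$.
\end{proof}

\begin{lemma}\label{divq}
Fix $M$. If $\deg q\leqslant n$ and $y\in(q-1)M$, then $y=(q-1)x$ for some $x\in M$ with $\|x\|\leqslant(2^n\|y\|)^C$.
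\end{lemma}

\begin{proof}
Put $K=2^n\|y\|$. We apply Lemma~\ref{reduce}. Condition (1) follows from \eqref{flat} and Theorem~\ref{division}, applied to $((q^\flat-1)I\mid F)$, where $F$ presents $M$. In (3) the solution is unique, and Corollary~\ref{preimage} bounds its norm in $M'$. In (4), lift the unique solution in $M/M'$ to $x_1\in M$ of norm at most $K^C$. Then $y-(q-1)x_1$ lies in $(q-1)M'$. Its norm in $M'$ is at most $K^C$ by Corollary~\ref{preimage}, so we can finish the division in $M'$.

It remains to check (2), for $M=R/P$ and $q-1\notin P$. The solution $x$ is unique. By Theorem~\ref{asch} it has a representative $f\in R$ with $\deg f,\ \log\|f\|\leqslant K^C$. If $P$ contains a rational prime $p$, it suffices to reduce the coefficients of $f$ modulo $p$. So let $P\cap\Z=0$, and let $V$ be the zero set of $P$. We claim that there is $w\in R\setminus P$, with $\deg w\leqslant C$ and $\|w\|\leqslant Cn$, such that
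\begin{equation}\label{pointwise}
|w^2f|\leqslant K^C\quad\text{on }V\cap\cU(2K).
\end{equation}
We know that $|(q-1)f|\leqslant4K$ on $V\cap\cU(K)$.

Suppose that $q$ is algebraic over $\Q$ in $R/P$. Then it takes a constant value, different from $1$, on each component of $V$. Evaluate it at a fixed algebraic point of that component. Liouville's inequality gives $|q-1|\geqslant2^{-Cn}$, so $w=1$ works.

Otherwise, fix derivations of $R$ which preserve $P$ and span the derivations of the fraction field of $R/P$. One of them, say $\mathcal D$, has $\mathcal Dq\notin P$. For $q=t^a$ put
\[w=q^{-1}\mathcal Dq=\sum_ia_it_i^{-1}\mathcal Dt_i.\]
Let $\xi\in V\cap\cU(2K)$ with $w(\xi)\neq0$. The integral curve $\gamma$ of the vector field $\mathcal D$ through $\xi$ stays in $V\cap\cU(K)$ for complex times of modulus at most $\rho=1/(CK)$. On the unit disc put
\[g(\tau)=q(\gamma(\rho\tau))-1,\qquad X(\tau)=f(\gamma(\rho\tau)).\]
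Then $|g|\leqslant5$ and $|gX|\leqslant4K$, and $\lambda=|g'(0)|$ satisfies $\rho|w(\xi)|/4\leqslant\lambda\leqslant5$.

For $|\tau|\leqslant1/2$, Cauchy's estimate gives $|g(\tau)-g(0)-g'(0)\tau|\leqslant10|\tau|^2$. So on the circle $|\tau|=\lambda/20$ we have $|g-g(0)|\geqslant\lambda^2/40$. Therefore $|g|\geqslant\lambda^2/80$ either at $0$ or on the whole circle. In both cases, using the maximum principle in the second, $\lambda^2|X(0)|\leqslant320K$. This proves \eqref{pointwise}.

By Lemmas~\ref{extend} and~\ref{round}, the element $\Delta w^2x$ of $R/P$ has norm at most $K^C$. Apply Theorem~\ref{division} to the row formed by $\Delta w^2$ and the generators of $P$, which has bounded format. As $R/P$ is a domain, the resulting coefficient of $\Delta w^2$ represents $x$. Hence $\|x\|\leqslant K^C$.
\end{proof}

\subsection{Proof of Proposition~\ref{main2}}\label{sproof}

\begin{proof}
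Let $(m,q)$ and $(m',q)$ be conjugate elements of length at most $n$. Then $\|m\|,\|m'\|\leqslant Cn$, and $q$ comes from an element of $T$ of degree at most $n$. Put $\eta=\eta_M(n)$.

By Lemma~\ref{orbit} there is $r$ with $\deg r\leqslant2^{Cn\eta}$ such that $y=rm-m'$ lies in $(q-1)M$. We have $\|y\|\leqslant2^{Cn\eta}$. So Lemma~\ref{divq} gives a solution of \eqref{conj} with $\|x\|\leqslant2^{Cn\eta}$. If $G=M\rtimes T$, then $(x,r)$ has length at most $C(\|x\|^2+\deg r)$, and we are done.

Now let $M$ be the Magnus module. Suppose that $q$ has infinite order in $\bar T$. Since $\partial m=\partial m'=q-1$, applying $\partial$ to \eqref{conj} gives
\[(r-1)(q-1)=(q-1)\partial x.\]
The element $q-1$ is not a zero divisor in $\Z\bar T$, so $\partial x=r-1$. Thus $(x,r)\in G$, and \eqref{length} bounds its length.

Finally, there are only finitely many $q\in\bar T$ of finite order. For each of them, consider the fixed homomorphism
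\[\phi:M\to M\oplus\Z\bar T,\qquad\phi(x)=((q-1)x,\partial x).\]
The pair $(x,r)$ is a conjugator in $G$ exactly when $r(m,1)-(m',1)=\phi(x)$. Apply Lemma~\ref{orbit} to the cokernel of $\phi$, with the identity in place of $q$. This gives $\deg r\leqslant2^{Cn}$. Corollary~\ref{preimage} then gives $\|x\|\leqslant2^{Cn}$, and \eqref{length} applies again.
\end{proof}

\section{The Groups $\Z^d\rtimes\Z$}\label{scyc}

\subsection{The Word Metric}

Write $\varphi=\varphi_s\exp\nu$, where $\varphi_s$ is semisimple, $\nu$ is nilpotent, and the two are commuting rational matrices. Choose an algebraic Jordan basis of $\C^d$ which is stable under complex conjugation. On a block $e_1,\dots,e_b$ we have $\varphi_s=\lambda$ and $\nu e_i=e_{i+1}$, where $e_{b+1}=0$. Call the block \emph{neutral} if $|\lambda|=1$. Let $x_h$ be the component of $x$ in the other blocks, and put
\[\ell(x)=\log(1+|x_h|)+\sum_{\text{neutral blocks}}\ \sum_i|x_i|^{1/i}.\]
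The following estimate is standard.

\begin{lemma}\label{metric}
The length of $(x,r)\in\Z^d\rtimes\Z$ equals $|r|+\ell(x)$, up to multiplicative and additive constants.
\end{lemma}

\begin{proof}
For a word of length $n$, the vector $x$ is a sum of at most $n$ vectors $\varphi^jv$, with $|j|\leqslant n$ and $v$ bounded. So $\ell(x)\leqslant Cn$.

Conversely, let $\ell(x)\leqslant n$. We may measure length in $\mathbb R^d\rtimes\Z$, where our group is cocompact. By taking real parts, it suffices to bound the length in $\C^d\rtimes\Z$. The expanding and contracting parts of $x_h$ are images of bounded vectors under powers $\varphi^{\pm Cn}$. In a neutral block, for $|y|\leqslant Cn$, the vector
\[(\lambda^{-n}\varphi^n-1)^{i-1}ye_1=yn^{i-1}e_i+\sum_{i'>i}O(n^{i'})e_{i'}\]
has length at most $Cn$. Use these vectors to clear the coordinates of $x$ in order.
\end{proof}

\subsection{Proof of Theorem~\ref{cyclic}}

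\begin{proof}
The element $(x,r)$ conjugates $(m,j)$ to $(m',j)$ exactly when $\varphi^rm-m'=(\varphi^j-1)x$. For the upper bound, let these two elements have length at most $n$.

Suppose $j\neq0$. Multiplying the conjugator by a power of $(m,j)$, we may assume $|r|\leqslant n$. Then $y=\varphi^rm-m'$ has $\ell(y)\leqslant Cn$. On the blocks that are not neutral, $(\varphi^j-1)^{-1}$ is bounded independently of $j$. On a neutral block with $\delta=|\lambda^j-1|\neq0$, expanding $(\varphi^j-1)^{-1}$ in powers of $j\nu$ gives $|x_i|\leqslant C(n/\delta)^i$.

On a block with $\lambda^j=1$ we have $\varphi^j-1=j\nu(1+j\nu/2+\cdots)$. So for $i<b$ we get $|x_i|\leqslant Cn^{i+1}$, and hence $|x_i|^{1/i}\leqslant Cn^c$. The last basis vectors of these blocks span $\ker(\varphi^j-1)$, which is one of finitely many rational subspaces. Changing $x$ by a lattice vector in it makes the last coordinates bounded. Altogether $\ell(x)\leqslant C(n^c+n\Theta(n))$.

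Suppose $j=0$, so that $\varphi^rm=m'$ and we can take $x=0$. If $m_h\neq0$, consider the first nonzero coordinate of $m$ in a block with $|\lambda|\neq1$. It is multiplied by $\lambda^r$. By Liouville's inequality, this coordinate has modulus between $C^{-n}$ and $C^n$ for both $m$ and $m'$. So $|r|\leqslant Cn$.

If $m_h=0$, then by Kronecker's theorem $\varphi_s$ has finite order on the rational span of the orbit of $m$. If $\nu m=0$, then $r$ can be taken bounded. Otherwise let $a\geqslant1$ be maximal with $\nu^am\neq0$. Then
\[\varphi_s^{-r}\nu^{a-1}m'=\nu^{a-1}m+r\nu^am.\]
Here $m$ and $m'$ have Euclidean norm at most $Cn^c$, and $\nu^am$ is a nonzero rational vector with bounded denominator. So $|r|\leqslant Cn^c$.

We turn to the lower bounds. Let $c\geqslant2$. On the sum of the blocks whose eigenvalues are roots of unity, $\varphi_s$ has some finite order $e$. Choose a lattice vector $m$ in this sum such that $\nu m\neq0$ lies in the image of $\nu^{c-1}$. For $r=en^c$, the vector $\varphi^rm=m+r\nu m$ has length at most $Cn$. The orbit of $m$ is infinite, so every conjugator from $(m,0)$ to $(\varphi^rm,0)$ has second coordinate $r$. Hence $n^c\preccurlyeq\CL_G(n)$.

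Finally, let $\lambda$ and $j\leqslant n$ realize $\Theta(n)$, and let $e_1$ be the first vector of a block of $\lambda$. Let $x$ be a lattice vector nearest to $n(\varphi^j-1)^{-1}(e_1+\bar e_1)$, where the inverse is taken on the two blocks. Then $m'=(1-\varphi^j)x$ has length at most $Cn$, and $(0,j)$ is conjugate to $(m',j)$. Every conjugator has the same $e_1$-coordinate as $x$, which has modulus at least $n\Theta(n)-C$. By Lemma~\ref{metric}, $n\Theta(n)\preccurlyeq\CL_G(n)$.
\end{proof}

\section{Examples and Further Comments}\label{sex}

\subsection{Groups with Large Conjugator Length}

In the examples, a unipotent generator converts a large integer into a long conjugator. The Heisenberg group is used in a similar way in \cite{BRS}. Here the large integer appears only after we pass to $M_q$.

\begin{proof}[Proof of Theorem~\ref{main}(2)]
Let
\[M=\Z\bigl[\tfrac12,\,t^{\pm1},\,(1+t)^{-1}\bigr][\varepsilon]/(\varepsilon^2).\]
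Let $T=\langle b,t,s,u\rangle\cong\Z^4$, with the generators acting as multiplication by $2$, $t$, $1+t$ and $1+\varepsilon$. Then $M$ is a cyclic $R$-module. Put $G=M\rtimes T$.

By Bieri and Strebel \cite[Theorem 3.1]{BS}, $G$ is finitely presented if there are finitely many elements of $R$, each acting as the identity on $M$, such that every nonzero homomorphism $\chi:T\to\mathbb R$ is strictly positive or strictly negative on the support of one of them. Take
\[2b^{-1},\qquad2u-u^2,\qquad s-t,\qquad st^{-1}-t^{-1},\qquad s^{-1}+ts^{-1}.\]
The first two cover the cases $\chi(b)\neq0$ and $\chi(u)\neq0$. Otherwise the numbers $0$, $\chi(t)$, $\chi(s)$ are not all equal, so one of them is a strict maximum or a strict minimum. The last three elements cover these three possibilities, in that order. So $G$ is finitely presented.

Let $q=tb^{-n}$. Since $\varepsilon=(u-1)\cdot1$, the elements
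\[(1,q)\qquad\text{and}\qquad(1+\varepsilon t^n,q)\]
have length at most $Cn$. Passing to $M_q$ sets $t=2^n$. So $M_q$ is a subring of $\Q[\varepsilon]/(\varepsilon^2)$, in which $1+\varepsilon t^n=1+2^{n^2}\varepsilon$.

An element $r\in T$ with $u$-exponent $j$ acts on $M_q$ as a rational multiple of $1+j\varepsilon$. By \eqref{conj}, the two elements are conjugate, with $r=u^{2^{n^2}}$, and every conjugator has $j=2^{n^2}$. Hence $2^{n^2}\preccurlyeq\CL_G(n)$. The upper bound is Theorem~\ref{main}(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{others}]
Suppose that $G'\otimes\Q$ is finite-dimensional. The Magnus module $M$ is an extension of $G'$ by the augmentation ideal $I$ of $\Z\bar T$. So $M_q$ is an extension of a quotient of $G'$ by $I_q$. The kernel of $I_q\to\Z[\bar T/\langle q\rangle]$ is a trivial module. Hence each associated variety of $(M_q)_\C$ is either a point in the finite support of $G'\otimes\C$, or a subtorus translated by a torsion point. Thus $\eta_M$ is bounded, and Proposition~\ref{main2} gives $\CL_G(n)\preccurlyeq2^n$.

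This bound is attained by $\Z[\frac12][\varepsilon]/(\varepsilon^2)\rtimes\langle b,u\rangle$. There the module elements $1$ and $1+2^n\varepsilon$ have length at most $Cn$, and every conjugator between them has $u$-exponent $2^n$.

For $n^n$, let $M=\Z[t^{\pm1}][\varepsilon,\omega]/(\varepsilon^2,\omega^2)$. Let the generators of $T=\langle t,u,v,w\rangle\cong\Z^4$ act as $t$, $1+\varepsilon$, $1+\omega t$ and $1+\omega$, and put $G=M\rtimes T$. If $q$ has nonzero $t$-exponent, then $(M_q)_\C$ is supported on torsion points. Otherwise $q$ acts unipotently, and $M_q$ is small. So $\eta_M(n)\leqslant C\log n$ by Lemma~\ref{height}, and $\CL_G(n)\preccurlyeq n^n$.

For the lower bound take $q=vw^{-n}$, which acts as $1+\omega(t-n)$. The submodule of $M_q$ generated by $\omega$ is $\Z[1/n][\varepsilon]/(\varepsilon^2)$, with $t$ acting as $n$. As before, $(\omega,q)$ and $(\omega(1+\varepsilon t^n),q)$ are conjugate elements of length at most $Cn$, and every conjugator has $u$-exponent $n^n$.
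\end{proof}

\subsection{Further Comments}

The exponent $n^2$ has a simple origin. A word of length $n$ can impose one relation $q=1$, which can single out a point of height about $n$. It can also supply a polynomial of degree $n$ to be evaluated at that point. This product enters only through condition (iii) in Lemma~\ref{orbit}. Every other step of the proof costs at most a factor $2^{Cn}$ and a fixed power.

Theorem~\ref{main} determines the top of the range in the first part of Question~\ref{question}. We have not described all the functions below it, and we have not treated polycyclic groups that are not metabelian. In particular, we do not know whether a metabelian group can have conjugator length $2^{n^\alpha}$ with $1<\alpha<2$.

\begin{thebibliography}{99}
\bibitem{Asch} M. Aschenbrenner, \emph{Ideal membership in polynomial rings over the integers}, J. Amer. Math. Soc. 17 (2004), 407--441.
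\bibitem{BS} R. Bieri and R. Strebel, \emph{Valuations and finitely presented metabelian groups}, Proc. London Math. Soc. (3) 41 (1980), 439--464.
\bibitem{BR1} M. R. Bridson and T. R. Riley, \emph{Linear Diophantine equations and conjugator length in 2-step nilpotent groups}, arXiv:2506.01239.
\bibitem{BR2} M. R. Bridson and T. R. Riley, \emph{The lengths of conjugators in the model filiform groups}, preprint, 2025.
\bibitem{BRS} M. R. Bridson, T. R. Riley and A. W. Sale, \emph{Conjugator length in finitely presented groups}, arXiv:2607.20401.
\bibitem{DO} T. Davis and A. Olshanskii, \emph{Subgroup distortion in wreath products of cyclic groups}, J. Pure Appl. Algebra 215 (2011); arXiv:1009.4364.
\bibitem{DV} J. Der\'e and K. Vandermeersch, \emph{Conjugator length in nilpotent groups}, arXiv:2609.14190.
\bibitem{DS} L. van den Dries and K. Schmidt, \emph{Bounds in the theory of polynomial rings over fields. A nonstandard approach}, Invent. Math. 76 (1984), 77--91.
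\bibitem{DOC} A. J. Duncan and L. O'Carroll, \emph{A full uniform Artin--Rees theorem}, J. Reine Angew. Math. 394 (1989), 203--207.
\bibitem{EH} D. Eisenbud and M. Hochster, \emph{A Nullstellensatz with nilpotents and Zariski's main lemma on holomorphic functions}, J. Algebra 58 (1979), 157--161.
\bibitem{Hor} L. H\"ormander, \emph{An Introduction to Complex Analysis in Several Variables}, 3rd ed., North-Holland, 1990.
\bibitem{Kh} O. Kharlampovich, \emph{A finitely presented solvable group with unsolvable word problem}, Izv. Akad. Nauk SSSR Ser. Mat. 45 (1981), 852--873.
\bibitem{KPS} T. Krick, L. M. Pardo and M. Sombra, \emph{Sharp estimates for the arithmetic Nullstellensatz}, Duke Math. J. 109 (2001), 521--598.
\bibitem{Magnus} W. Magnus, \emph{On a theorem of Marshall Hall}, Ann. of Math. 40 (1939), 764--768.
\bibitem{Masser} D. W. Masser, \emph{Linear relations on algebraic groups}, in New Advances in Transcendence Theory, Cambridge Univ. Press, 1988, 248--262.
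\bibitem{MU} A. Miasnikov and A. Ushakov, \emph{Quantum polynomial-time conjugacy in metabelian groups}, arXiv:2610.27250.
\bibitem{Noskov} G. A. Noskov, \emph{On conjugacy in metabelian groups}, Mat. Zametki 31 (1982), 495--507.
\bibitem{Sale1} A. W. Sale, \emph{Conjugacy length in group extensions}, Comm. Algebra 44 (2016); arXiv:1211.3144.
\bibitem{Sale2} A. W. Sale, \emph{The geometry of the conjugacy problem in wreath products and free solvable groups}, J. Group Theory 18 (2015); arXiv:1307.6812.
\bibitem{Wang} W. Wang, \emph{Dehn functions of finitely presented metabelian groups}, J. Group Theory 24 (2021); arXiv:2010.03637.
\bibitem{Zhang} S. Zhang, \emph{Positive line bundles on arithmetic varieties}, J. Amer. Math. Soc. 8 (1995), 187--221.
\end{thebibliography}

\end{document}
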